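\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\s}{\mathbf s}
\newcommand{\tF}{\mathsf F}
\newcommand{\tE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\hf}{\frac12}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Rind}{\operatorname{Rind}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\pf}{\noindent{\em Proof}: }
\newcommand{\done}{\hfill$\square$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{\normalsize\bf BOTT--BOREL--WEIL THEOREM FOR THE\\
QUANTUM GENERAL LINEAR SUPERGROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The composition factors of the cohomology of all irreducible homogeneous super
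vector bundles over the flag superspaces of $GL_q(m|n)$ are determined, for $q$
not a root of unity and for $q=1$. No condition is imposed on the parabolic
subgroup, the highest weight or the cohomological degree. For line bundles, and
for bundles built from tensor irreps, the multiplicities of an irreducible
module are given by a product over the caps of its cap diagram. For a general
bundle they are given by a finite linear combination of such products. A
vanishing criterion and a semisimplicity theorem are deduced, and every space of
global sections is shown to be multiplicity free.
\end{abstract}

\section{\normalsize INTRODUCTION}
For a reductive group, the cohomology of an irreducible homogeneous bundle on a
flag variety lies in at most one degree, and is irreducible there. Both
statements fail for supergroups. The problem of finding their replacement was
posed by Manin in 1981 (see \cite{Sam}), and has remained largely open
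\cite{SS2}. For $GL(m|n)$, typical and generic weights were treated by Penkov
and Serganova \cite{Pe,PS}. The distinguished Borel subgroup is fully
understood; see Coulembier \cite{Co}, who also studies generic weights for the
other Borel subgroups. Serganova \cite{Se} found the multiplicities for dominant
weights and certain maximal parabolic subgroups; see also \cite{GS}. More
recently Sam and Snowden \cite{SS1} computed the cohomology of the structure
sheaves of super Grassmannians and of some other flag supervarieties. Sam
\cite{Sam} extended this to Schur functors of the tautological bundles, in a
range of parameters.

Parabolic induction for $GL_q(m|n)$ was introduced by Zhang \cite{Z98}. His
Borel--Weil theorem identifies the part of an induced module which is polynomial
in the matrix elements of the vector irrep, or in those of its dual, as a tensor
irrep or zero. In \cite{Z04} he computed all the cohomology groups for the
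distinguished parabolic subgroups, when the inducing module is an irrep of an
even Levi factor or a dual Kac module. In those cases the cohomology lies in one
degree.

This paper finds the multiplicity of every irreducible module in every
cohomology group of every irreducible bundle, for parabolic subgroups containing
any of the non-conjugate Borel subgroups. The result is stated in Propositions
\ref{product} and \ref{general}, and appears to be new for $q=1$ as well. We do
not treat roots of unity. Nor do we determine the extensions between the
composition factors, except in the semisimple case of Proposition
\ref{consequences}.

Several of our tools are borrowed. Reduction to rank one is the method of
Demazure and Penkov \cite{Pe}. Computing cohomology recursively with translation
functors is the method of \cite{Se,GS}. Cap diagrams and the $q=1$ cases of
Lemmas \ref{translation} and \ref{parity} are due to Brundan and Stroppel
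\cite{Br,BS}, and the parity argument follows \cite{CPS}. Induction from
characters of $gl(1|1)$ is used in category $\mathcal O$ in \cite{CLW,Hi}, and
symmetric polynomials enter \cite{SS1} much as they enter Lemma \ref{local}.
The shape of the formula was suggested by Webster's tensor product algebras and
their Floer theoretic description \cite{We,ALR}, which the proof does not use.

In section 2 we recall the facts needed about $U_q(gl(m|n))$. In section 3 we
turn derived induction into an associative product, so that a cohomology
computation becomes a computation with words, and we find the rules for
rearranging words. Section 4 proves the Bott--Borel--Weil theorem by removing one
cap at a time. Section 5 gives consequences and examples.

\section{\normalsize FINITE DIMENSIONAL REPRESENTATIONS OF $U_q(gl(m|n))$}
\subsection{\normalsize Parity sequences}
Fix $q\in\C^\times$ which is not a root of unity, or $q=1$. In the latter case
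ordinary enveloping superalgebras are meant. A parity sequence
$\s=(s_1,\dots,s_{m+n})$ has $m$ entries $+1$ and $n$ entries $-1$. It determines
a Borel subalgebra of $gl(m|n)$ and a Hopf superalgebra $U_\s$ with generators
$K_k^{\pm1},e_k,f_k$ \cite{Ya1}. The {\em distinguished} sequence
$(+^m,-^n)$ gives the algebra of \cite{Z98}.

All modules are locally finite and are sums of weight spaces. The weights are
$\lambda=\sum\lambda_k\epsilon_k$ with $\lambda_k\in\Z$. On weight $\lambda$,
$K_k$ acts by $q^{s_k\lambda_k}$ and the parity is $\sum_{s_k=-1}\lambda_k$.
We call such $U_\s$-modules $G$-modules, where $G=GL_q(m|n)$ with the sequence
$\s$ understood. Let $\E$ be the vector module, and $\Ber$ the one dimensional
module of weight $\sum s_k\epsilon_k$.

The {\em word} of a weight $\lambda$ has as its $k$-th letter
\[
\begin{array}{lll}
x_{a_k},& a_k=\lambda_k-(s_1+\dots+s_{k-1}),&\mbox{if } s_k=+1,\\
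y_{a_k},& a_k=-\lambda_k-(s_1+\dots+s_{k}),&\mbox{if } s_k=-1.
\end{array}
\]
Up to a common constant, $a_k=(\lambda+\rho,\epsilon_k)$. The {\em core} of a
word is the function $a\mapsto\#x_a-\#y_a$ on $\Z$. We use four known facts.

\begin{itemize}
\item[(F1)] $U_\s$ has a PBW basis of ordered monomials in the root vectors and
the $K_k^{\pm1}$. A standard parabolic or Levi subalgebra is spanned by the
monomials in its own root vectors and the $K_k^{\pm1}$ \cite{Ya1,Z93,LZ}.
\item[(F2)] Suppose $s_k\neq s_{k+1}$, and let $\s'$ be $\s$ with these entries
interchanged. There is an algebra isomorphism $U_\s\to U_{\s'}$, the {\em odd
reflection}, with the following properties \cite{Ya2,He,LZ}. It interchanges
$K_k$ with $K_{k+1}$, and $e_k$ with $f_k$ up to Cartan factors. It sends
$e_{k\pm1}$, $f_{k\pm1}$ to their $q$-commutators with $e_k$, $f_k$ respectively,
and fixes the other generators up to scalars. Its inverse has the same form, and
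we take it as the reverse reflection.
\item[(F3)] For each $r\geq1$ there is a central element acting on highest weight
modules by $\sum_ks_kq^{2ra_k}$, or by $\sum_k s_ka_k^r$ if $q=1$. For $q\ne1$
it is a combination of quantum supertraces \cite{ZG,LWY}; for $q=1$ see
\cite{CW}.
\item[(F4)] Modules over $U_q(gl(m))$ are completely reducible and obey the
classical Bott--Borel--Weil theorem \cite{APW}.
\end{itemize}

By (F3), every $G$-module is a direct sum of components indexed by cores. The
odd reflections give equivalences between the module categories for different
$\s$, and these preserve characters once the coordinates are permuted. We write
$X\simeq Y$ if a composite of such equivalences carries $X$ to an object
isomorphic to $Y$. On the highest weight of an irreducible module an odd
reflection acts by the usual rule
\begin{equation}\label{oddrule}
x_ay_b\leftrightarrow y_bx_a\quad(a\neq b),\qquad
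x_ay_a\leftrightarrow y_{a+1}x_{a+1},
\end{equation}
so it preserves cores. We never need it to respect tensor products.

\subsection{\normalsize Cap diagrams and Kac modules}
Let $\s$ be distinguished. The finite dimensional irreps correspond to the words
in which the subscripts of the $x$'s strictly decrease and those of the $y$'s
strictly increase \cite{Z93}. Such a word is recorded by its {\em diagram}
$\nu$, drawn on the vertices $\Z$. The vertex $a$ is labelled $\times$ if only
$x_a$ occurs, and $\circ$ if only $y_a$ occurs. These are the {\em core vertices},
and all others are {\em free}. If both letters occur, $a$ is the left end of a
{\em cap}. Working from right to left, we join each left end to the nearest free
vertex on its right which is not yet the end of a cap.

Thus caps do not cross, and every free vertex under a cap is the end of a cap.
Every picture with these properties arises. A cap with no cap below it is
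{\em minimal}. Put
\[
\operatorname{pos}(a)=a-\#\{\mbox{core vertices}<a\},\qquad
|\nu|=\sum_{\text{left ends }a}\operatorname{pos}(a).
\]
We denote the irrep by $L(\nu)$, and use the same name for its image under odd
reflections.

Let $\Delta(\nu)$ and $\nabla(\nu)$ be the Kac module and the dual Kac module.
Exactly as for $q=1$ \cite{Br}, (F1) and (F4) make the finite dimensional modules
a highest weight category. In detail, $\Delta(\nu)$ and $\nabla(\nu)$ have the
same character. The irrep $L(\nu)$ is the head of the first and the socle of the
second, and their other composition factors have lower highest weights. There are
enough finite dimensional projectives, and they have $\Delta$-flags. The tensor
product of $\Delta(\nu)$ with a finite dimensional module also has a
$\Delta$-flag. The space $\Ext^*(\Delta(\nu),\nabla(\xi))$ is $\C$ in degree $0$
if $\nu=\xi$, and zero otherwise. Finally, a duality fixes the irreps and
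interchanges $\Delta(\nu)$ with $\nabla(\nu)$.

A diagram without caps is the only one with its core. In that case
$L(\nu)=\Delta(\nu)=\nabla(\nu)$ is projective and injective.

\section{\normalsize INDUCED REPRESENTATIONS}
\subsection{\normalsize Parabolic induction}
A parabolic subgroup $P$ corresponds to the subalgebra generated by all the
$K_k^{\pm1}$ and $f_k$, and some of the $e_k$. The omitted $e_k$ cut $\s$ into
segments, and the Levi factor $M$ is the product of the corresponding general
linear supergroups. If all $e_k$ are omitted we write $P=B$. The opposite
parabolic subgroups are covered by reversing the order of the indices.

We regard $M$-modules as $P$-modules, the remaining $f_k$ acting by zero. All
irreducible $P$-modules arise in this way. The {\em degree} of a weight is the
list of the sums of its coordinates over the segments.

Let $\ind_P^G$ be the right adjoint of restriction, and $\Rind_P^G$ its derived
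functor on bounded below complexes. The cohomology of the bundle with fibre $V$
is that of $\Rind_P^GV$ (compare \cite{Z04}); for $q=1$ it is
$H^*(G/P,G\times_PV)$. For a complex $X$ put
\[
h_\nu(X)=\sum_r\,[H^r(X):L(\nu)]\,t^r .
\]
No finiteness is assumed in advance. By adjunction, $\Rind$ is transitive and
commutes with outer tensor products. It also commutes, naturally, with tensoring
on either side by a bounded complex of $G$-modules (the tensor identity).

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] Let $V,V'$ be $M$-modules of degrees $\delta,\delta'$. Then
$\Ext^*_P(V,V')=0$ unless $\delta-\delta'$ is the degree of a sum of positive
roots. If $\delta=\delta'$, then $\Ext^*_P(V,V')=\Ext^*_M(V,V')$.
\item[(b)] If $P'\subset P$ is parabolic and $V$ is a complex of
$(P'\cap M)$-modules, then $\Rind_{P'}^PV$ is the inflation of
$\Rind_{P'\cap M}^MV$.
\item[(c)] The cohomology of $\Rind_B^G\lambda$ has the core of $\lambda$.
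\end{enumerate}
\end{lemma}
\pf Put $\mathcal O=\ind_M^P\C$. By the tensor identity,
$\ind_M^PY=Y\otimes\mathcal O$, so this functor is exact and faithful. By (F1)
the degrees of $\mathcal O$ are those of sums of positive roots, and its part of
degree zero is $\C$. Resolve $V'$ by modules induced from injective $M$-modules,
introducing at each step no unnecessary degrees. All degrees in the resolution
lie above $\delta'$, and its part of degree $\delta'$ is an injective resolution
over $M$. This gives (a).

By (F1), $\mathcal O$ restricts to $\ind_{P'\cap M}^{P'}\C$. Hence
\[
\ind_M^P\Rind_{P'}^PV=\Rind_{P'}^P(V\otimes\mathcal O)
=\Rind_{P'\cap M}^PV=\ind_M^P\Rind_{P'\cap M}^MV .
\]
So the natural map $\Rind_{P'}^PV\to\Rind_{P'\cap M}^MV$ over $M$ is an
isomorphism. It is left inverse to the natural map over $P$ from the inflation,
and (b) follows.

For (c), take the resolution used in (a), with $P=B$ and $V'=\lambda$. Its
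weights are bounded below, so its terms are injective among all weight
$B$-modules, locally finite or not. Coinducing to $U_\s$ gives an injective
resolution of a dual Verma module in the category of weight modules. The locally
finite part of this resolution is $\Rind_B^G\lambda$. A central element acts on
the dual Verma module by the scalar in (F3), so it acts on the resolution by a
map homotopic to that scalar.\done

\subsection{\normalsize Induction product}
Let $X$ and $Y$ be complexes for parity sequences $\s'$ and $\s''$, with $\s'$ of
type $(m'|n')$. Let $P$ be the parabolic subgroup for the concatenated sequence
$\s'\s''$ with these two segments. Define
\[
XY=\Rind_P^G\big(X\boxtimes(\Ber^{m'-n'}\otimes Y)\big).
\]
This product is exact in each variable, and associative by Lemma
\ref{formal}(b). By (F2), an odd reflection inside a segment preserves $P$ and
acts on the corresponding factor of $M$. So the product respects $\simeq$.

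Identify $x_a$ and $y_a$ with the characters of $GL_q(1|0)$ and $GL_q(0|1)$
having these words. Then $\Rind_B^G\lambda$ is the product of the letters of the
word of $\lambda$. More generally, for an irreducible $P$-module $V$,
\begin{equation}\label{bundle}
\Rind_P^GV=L(\mu_1)L(\mu_2)\cdots L(\mu_N).
\end{equation}
The diagram $\mu_j$ is read from the $j$-th segment of the word of the highest
weight of $V$, using (\ref{oddrule}).

By (F1) and (F4), the word of a diagram $\nu$ is $\nabla(\nu)$, placed in degree
zero. It follows that {\em the core of $XY$ is the sum of the cores of $X$ and
$Y$}. Indeed, it suffices to take $X$ and $Y$ irreducible. Embed them in dual Kac
modules, whose product is a word and is covered by Lemma \ref{formal}(c). The long
exact sequence then gives the claim for $H^r(XY)$ by induction on $r$.

In rank two, (F4) and a direct calculation for $gl(1|1)$ give
\begin{equation}\label{ranktwo}
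\begin{gathered}
x_ax_a=y_ay_a=0,\qquad x_ay_b\simeq y_bx_a\quad(a\neq b),\\
x_ax_b\cong x_bx_a[-1],\qquad y_by_a\cong y_ay_b[-1]\quad(a<b).
\end{gathered}
\end{equation}
For $c\in\Z+\hf$ let $\ell_c$ be the character $\Ber^{c-1/2}$ of $GL_q(1|1)$,
with $\s=(+,-)$. Transporting $y_ax_a$ to this sequence, we have non-split
extensions
\begin{equation}\label{ses}
0\to\ell_{a+\hf}\to x_ay_a\to\ell_{a-\hf}\to0,\qquad
0\to\ell_{a-\hf}\to y_ax_a\to\ell_{a+\hf}\to0.
\end{equation}
Call their classes $\alpha$ and $\beta$. The $GL_q(1|1)$-modules with zero core
are the graded modules over the exterior algebra on $e_1,f_1$. Therefore
$\Ext^*(\ell_c,\ell_c)=\C[u]$, where $u=\alpha\beta$ is proportional to
$\beta\alpha$. We introduce the auxiliary letter
\[
\kappa_c=\operatorname{cone}(u:\ell_c[-2]\to\ell_c).
\]
It has cohomology $\ell_c$ in degrees $0$ and $1$. Also
$\Ext^*(\ell_c,\kappa_c)=\C$, and hence $\Ext^2(\kappa_c,\kappa_c)=0$. By the
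octahedral axiom, for either choice of $b=c\pm\hf$, the object $\kappa_c$ is a
two term complex $Y\to Y'$ with $\{Y,Y'\}=\{x_by_b,\,y_bx_b\}$.

From now on a {\em word} is a product of letters $x_a,y_a,\ell_c,\kappa_c$. The
subscript of a letter is its {\em position}, and the letters $\ell_c,\kappa_c$
are called {\em lines}. We write $w_a$ for the subword formed by the letters
$x_a$ and $y_a$. Let $a_1,\dots,a_m$ be the positions of the letters other than
$y$'s, in order, and $b_1,\dots,b_n$ those of the letters other than $x$'s. Define
\[
\iota(W)=\sum_{k<l}\theta(a_l-a_k)+\sum_{k<l}\theta(b_k-b_l)
+\tfrac12\#\{\mbox{letters }\kappa\},
\qquad \bar h_\nu(W)=t^{-\iota(W)}h_\nu(W),
\]
where $\theta(z)=1,\hf,0$ for $z>0$, $z=0$, $z<0$. Any two lines contribute $1$
to these sums.

\subsection{\normalsize Translation functors and parity}
Let $X$ have core $\gamma$. Define $\tF_iX$ to be the component of $X\otimes\E$
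whose core is $\gamma$ with one unit moved from $i$ to $i+1$. Define $\tE_iX$ to
be the component of $X\otimes\E^*$ with one unit moved from $i+1$ to $i$. These
functors are exact and biadjoint. Filtering $\E$ and $\E^*$ over $P$ and using the
tensor identity, we get the natural {\em Leibniz triangles}
\[
X\,\tF_i(Y)\to\tF_i(XY)\to\tF_i(X)\,Y,\qquad
\tE_i(X)\,Y\to\tE_i(XY)\to X\,\tE_i(Y).
\]
Both functors kill the letters with positions outside $[i,i+1]$. Moreover
\[
\begin{array}{llll}
\tF_i:& x_i\mapsto x_{i+1},\ \ y_{i+1}\mapsto y_i,& x_{i+1},y_i\mapsto0,&
\ell_{i+\hf}\mapsto x_{i+1}y_i,\\
\tE_i:& x_{i+1}\mapsto x_i,\ \ y_i\mapsto y_{i+1},& x_i,y_{i+1}\mapsto0.&
\end{array}
\]

\begin{lemma}\label{translation}
\begin{enumerate}
\item[(a)] Suppose exactly one of $i,i+1$ is a core vertex of $\nu$. The functor
$\tF_i$ or $\tE_i$ which moves its label to the other vertex sends $L(\nu)$ to
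$L(\nu')$, where $\nu'$ is $\nu$ with the two vertices interchanged.
\item[(b)] Suppose $i$ and $i+1$ are free. Then $\tF_iL(\nu)=0$ unless $(i,i+1)$
is a cap. If it is a cap, then $\tF_iL(\nu)=L(\nu')$, where $\nu'$ has $\circ$ at
$i$ and $\times$ at $i+1$ in its place.
\end{enumerate}
\end{lemma}
\pf The assertions concern characters, so we may take $\s$ distinguished. By the
Leibniz triangles and (\ref{ranktwo}), the functor sends $\nabla(\nu)$ to a single
module $\nabla(\nu')$ in case (a). In case (b) it does so if exactly one of
$i,i+1$ is a left end, and it gives zero otherwise. Comparing characters, the same
holds for $\Delta(\nu)$. Now $L(\nu)$ is the image of a map
$\Delta(\nu)\to\nabla(\nu)$, so it is sent to $L(\nu')$ or to zero.

The factor $L(\nu')$ of $\nabla(\nu')$ must come from a factor $L(\xi)$ of
$\nabla(\nu)$ with $\xi'=\nu'$. In case (a) this forces $\xi=\nu$. In case (b),
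let $(i,i+1)$ be a cap of $\nu$, and let $\nu^+$ be obtained by moving its left
end to $i+1$. Then $\xi$ is $\nu$ or $\nu^+$. As $\nu^+$ is the higher weight,
$\xi=\nu$.

It remains to show that $\tF_iL(\nu^+)=0$. The map
$x_{i+1}y_{i+1}\to\ell_{i+\hf}\to x_iy_i$ from (\ref{ses}) becomes an isomorphism
under $\tF_i$. Multiply it by the remaining letters of $\nu$. By (\ref{ranktwo})
we get a map $\nabla(\nu^+)\to\nabla(\nu)$, up to $\simeq$ and a shift. This map
also becomes an isomorphism under $\tF_i$, so it is non-zero, and $L(\nu)$ occurs
in $\nabla(\nu^+)$. That factor accounts for the single copy of $L(\nu')$ in
$\tF_i\nabla(\nu^+)$.\done

\begin{lemma}\label{parity}
$\Ext^r(L(\nu),L(\xi))=0$ unless $r\equiv|\nu|-|\xi|\pmod 2$. Consequently, let
$X$ have finite dimensional total cohomology and a fixed core, and suppose that
$r-|\nu|$ has the same parity for all factors $L(\nu)$ of all $H^r(X)$. Then $X$ is
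a direct sum of shifts of irreducible modules.
\end{lemma}
\pf We may assume that $\nu$ and $\xi$ have the same core. We first prove the
vanishing for $\Ext^r(L(\nu),\nabla(\xi))$, by induction on the number of caps and
then on $r$. The case without caps is clear.

By Lemma \ref{translation}(a) and adjunction, we may move core vertices until
$\xi$ has a cap $(i,i+1)$. This does not change $|\nu|$ or $|\xi|$. In the notation
of the last proof, the Leibniz triangle gives
$0\to\nabla(\xi)\to\tE_i\nabla(\xi')\to\nabla(\xi^+)\to0$. Hence the sequence
\[
\Ext^{r-1}(L(\nu),\nabla(\xi^+))\to\Ext^r(L(\nu),\nabla(\xi))\to
\Ext^r(\tF_iL(\nu),\nabla(\xi'))
\]
is exact. We have $|\xi^+|=|\xi|+1$, and $|\nu'|-|\xi'|\equiv|\nu|-|\xi|$ when
$\tF_iL(\nu)\neq0$. So for the wrong parity both outer terms vanish. By duality the
vanishing also holds for $\Ext^r(\Delta(\xi),L(\nu))$.

Now filter a projective resolution $Q_\bullet$ of $L(\nu)$ by the highest weights
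in its $\Delta$-flags. The layers are
$\Delta(\mu)\otimes\Hom(Q_\bullet,\nabla(\mu))^*$. It follows, as in \cite{CPS},
that $\dim\Ext^r(L(\nu),L(\xi))$ is at most
\[
\sum_\mu\sum_{r_1+r_2=r}\dim\Ext^{r_1}(L(\nu),\nabla(\mu))\,
\dim\Ext^{r_2}(\Delta(\mu),L(\xi)).
\]
This proves the first claim. For the second, the extensions inside each $H^r(X)$
and the connecting maps between the truncations of $X$ all have the forbidden
parity.\done

\subsection{\normalsize Rearrangement of words}
\begin{lemma}\label{commute}
\begin{enumerate}
\item[(a)] For $z=\ell$ or $\kappa$ we have
$x_az_{a+\hf}\cong x_az_{a-\hf}[-1]$ and $y_az_{a-\hf}\cong y_az_{a+\hf}[-1]$.
Also $x_ay_ax_a\simeq x_a\kappa_{a-\hf}$ and $y_ax_ay_a\simeq y_a\kappa_{a+\hf}$.
\item[(b)] If $p$ is $x_a$ or $y_a$, and $p'$ is any letter of a different
position, then $p'p\simeq pp'[\iota(pp')-\iota(p'p)]$.
\end{enumerate}
\end{lemma}
\pf (a) Since $x_ax_ay_a=0$, multiplying $\alpha$ on the left by $x_a$ gives an
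isomorphism. This is the first claim for $\ell$. It follows for $\kappa$ because
$\alpha$ commutes with $u$ up to a scalar. It also shows that the cones of
$\beta\alpha$ and $\beta$ agree after multiplication by $x_a$, which gives
$x_a\kappa_{a-\hf}\simeq x_ay_ax_a$. For $y_a$, interchange $\alpha$ and $\beta$.

(b) If $p'$ is not a line, this is (\ref{ranktwo}). Next let $W$ be $p\ell_c$ or
$\ell_cp$. We claim that $\bar h_\nu(W)$ is $1$ if the unique cap of $\nu$ passes
over $c$, and $0$ otherwise. By (a), and its mirror image obtained from
$y_ax_ax_a=x_ay_ay_a=0$, we may assume $c\neq a+\hf$. If the cap is $(a-1,a+1)$,
Lemma \ref{translation}(a) lets us move $p$ to position $a+1$, without changing
$\iota(W)$. So we may assume that the cap is $(i,i+1)$. Then $\tF_iW=0$ unless
$c=i+\hf$. In that case $\tF_iW$ is a word of three letters with distinct
positions and the same $\iota$, so it is $\simeq L(\nu')[-\iota(W)]$. This proves
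the claim, and with it (b) for $p'=\ell_c$.

For $p'=\kappa_c$, choose $b=c\pm\hf$ different from $a$, and write $\kappa_c$ as
the corresponding complex $Y\to Y'$. The parity sequences of type $(2|1)$ or
$(1|2)$ form a chain, so there is only one way to identify their module
categories. By (\ref{ranktwo}), after the stated shift the complexes $p\kappa_c$
and $\kappa_cp$ are given by two maps between the same two modules. By the claim,
these modules have length two, with non-isomorphic factors $T$ and $T'$, and each
map has kernel and cokernel $T$. By Schur's lemma the two maps are proportional,
so the complexes are isomorphic.\done

By (b), the letters $x_a$ and $y_a$ may be moved past letters of other positions
without changing $\bar h_\nu$. In particular $W=0$ unless every $w_a$ is {\em
alternating}, that is, has no two equal letters in succession. Assume this, and put
\[
\eta_a=\begin{cases}+1,& w_a=(x_ay_a)^k,\ k\ge1,\\
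-1,& w_a=(y_ax_a)^k,\ k\ge1,\\ 0,&\mbox{otherwise}.\end{cases}
\]
Gather the letters of $w_a$ and apply (a) at the first of them. For a line
immediately after a first letter $x_a$, moving it from $a+\hf$ to $a-\hf$ lowers
$\iota$ by $1+\eta_a$. Replacing an initial $x_ay_ax_a$ by $x_a\kappa_{a-\hf}$
lowers $\iota$ by $\eta_a/2$. The case of a first letter $y_a$ is the mirror image.
We obtain the following rules, where $\vartheta=\pm1$.

\begin{itemize}
\item[(A)] If $w_a$ is non-empty, and $W'$ is obtained by moving a line from
$a-\vartheta/2$ to $a+\vartheta/2$, then
$\bar h_\nu(W)=t^{\vartheta\eta_a}\bar h_\nu(W')$.
\item[(B)] If $w_a$ has at least three letters, and $W'$ is obtained by deleting
two consecutive ones and inserting $\kappa_{a+\vartheta/2}$ anywhere, then
$\bar h_\nu(W)=t^{\vartheta\eta_a/2}\bar h_\nu(W')$.
\end{itemize}

\section{\normalsize QUANTUM BOTT--BOREL--WEIL THEOREM}
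\subsection{\normalsize The product formula}
Let $W$ be a word with all $w_a$ alternating, and let $\nu$ be a diagram of the
same type $(m|n)$ and the same core. For $a\in\Z$ let $n_a$ be the integer part of
half the length of $w_a$, and put $l_a=0$. For $c\in\Z+\hf$ let $n_c$ be the number
of letters $\kappa_c$, and $l_c$ the number of letters $\ell_c$. For a cap
$C=(i,j)$ of $\nu$ put
\[
D_C=\sum_{i<a<j}(n_a+l_a)-\#\{\mbox{caps below }C\},
\]
where $a$ runs over $\hf\Z$.

Call $C$ {\em marked} if $w_i$ or $w_j$ is non-empty. The unmarked caps are divided
into two kinds, working from the inside outwards. An unmarked cap is {\em even} if
$\sum_{i<a<j}n_a$ equals the number of caps below it which are not even. Otherwise
it is {\em odd}. With $[d]=(t^d-t^{-d})/(t-t^{-1})$, define
\[
\phi_C=\begin{cases}
0,& C\mbox{ marked},\ \eta_i=\eta_j,\\
t^{\pm\left(D_C+(n_i+n_j-1)/2\right)},& C\mbox{ marked},\ \pm(\eta_j-\eta_i)>0,\\
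t^{D_C-1/2}+t^{1/2-D_C},& C\mbox{ odd},\\
[D_C],& C\mbox{ even},
\end{cases}
\qquad\Phi_\nu(W)=\prod_C\phi_C .
\]

\begin{proposition}\label{product}
Let $W$ be any word in the letters $x_a,y_a,\ell_c$. Then $h_\nu(W)=0$ unless every
$w_a$ is alternating and $\nu$ has the core of $W$. In that case
\[
\sum_r\,[H^r(W):L(\nu)]\,t^r=t^{\iota(W)}\prod_{C}\phi_C .
\]
In particular, this gives the cohomology of every line bundle on $G/B$, for every
Borel subgroup $B$.
\end{proposition}

The first assertion has already been proved. To read the formula, place $n_a$ {\em
ordinary tokens} and $l_a$ {\em $\ell$-tokens} at each $a$. There are as many
tokens as caps. Suppose $\Phi_\nu(W)\neq0$, and let the caps take one token each,
from the inside outwards. A marked cap takes a token at one of its ends. When the
turn of an unmarked cap comes, $D_C$ tokens are left under it. If the cap is odd,
an ordinary token is among them, and it takes one. If it is even, they are all
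$\ell$-tokens and $D_C>0$, and it takes one.

So {\em if $\Phi_\nu(W)\ne0$, the tokens are matched with the caps, each token
lying under its cap or at one of its ends}. It follows that $\Phi_\nu(W)\neq0$ for
only finitely many $\nu$.

Call a word {\em pure} if it contains no $\kappa$ and every $w_a$ has at most one
letter. Call it {\em ordered} if the positions of its lines weakly increase from
left to right. We prove $\bar h_\nu(W)=\Phi_\nu(W)$ first for pure words and then
for ordered words, each time by induction on the number of caps. If there are no
caps, then $W\simeq L(\nu)[-\iota(W)]$ by (\ref{ranktwo}), as required.

\subsection{\normalsize Reduction to a cap with adjacent ends}
The next two steps preserve the number of caps, and can be carried out within
either class of words.

{\em Step 1. We may assume that every $w_a$ has at most two letters.} Apply (B) to
a longer $w_a$. This moves an ordinary token from $a$ to $a+\vartheta/2$. If $a$ is
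a core vertex, neither $\bar h_\nu$ nor $\Phi_\nu$ changes. If $a$ is an end of a
cap $C$, choose $\vartheta$ to point away from $C$. Only $\phi_C$ changes, and it
changes by the same factor $t^{\vartheta\eta_a/2}$ as $\bar h_\nu$. If $a$ is free
and is not the end of a cap, it carries an unmatched token before and after the
move, and $\Phi_\nu$ vanishes for both words.

{\em Step 2. We may assume that $\nu$ has a cap $(i,i+1)$.} Only core vertices lie
under a minimal cap. So it suffices to show that a core vertex $a$ may be
interchanged with a free vertex $a+1$. By (A), first move all lines from $a+\hf$ to
$a-\hf$; this changes neither side. Gather the letters with positions $a$ and
$a+1$, and apply the functor of Lemma \ref{translation}(a). If $w_a=x_a$, arrange
them as on the left of one of
\[
x_a\mapsto x_{a+1},\qquad x_ax_{a+1}y_{a+1}\mapsto x_ax_{a+1}y_a,\qquad
y_{a+1}x_{a+1}x_a\mapsto y_ax_{a+1}x_a .
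\]
Then only the displayed term of the Leibniz triangles survives. If $w_a=y_a$, the
same holds with $x$ and $y$ interchanged. In each case the patterns at $a$ and
$a+1$ are exchanged, and $\iota$ is unchanged. So neither $\bar h_\nu$ nor
$\Phi_\nu$ changes.

From now on $C=(i,i+1)$, $c=i+\hf$ and $\tau=x_{i+1}y_i$. Lemma
\ref{translation}(b) gives $h_\nu(W)=h_{\nu'}(\tF_iW)$.

\begin{lemma}\label{pure}
If $W$ is pure, then $\bar h_\nu(W)=\Phi_\nu(W)$ for all $\nu$ with the core of
$W$, and $W$ is a direct sum of shifts of irreducible modules.
\end{lemma}
\pf All caps are even. Let $W$ contain $d=D_C$ letters $\ell_c$. Then $\tF_iW$ is
an iterated extension of pure words $W_1,\dots,W_d$, where $W_p$ has $\tau$ in place
of the $p$-th $\ell_c$. We have $\iota(W_p)=\iota(W)+2p-1-d$. By induction, every
$\bar h_{\nu'}(W_p)$ equals $\prod_{C'\neq C}[D_{C'}]$. So $L(\nu')$ occurs in the
$W_p$ in degrees of one parity only, and nothing cancels in the long exact
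sequences. Summing over $p$ gives the factor $[d]$.

Now let $\Phi_\nu(W)\neq0$, and match each cap $C'$ with a token $z$. The sum
$\sum D_{C'}$ is obtained by adding, over these pairs, the number of caps above $z$
minus the number of caps above $C'$. Modulo $2$, this difference is the number of
free vertices from the left end of $C'$ up to $z$, since all of them are ends of
caps. Hence $\sum D_{C'}\equiv|\nu|$ up to a constant depending only on $W$. The
exponents in $[D]$ have the parity of $D-1$, so Lemma \ref{parity} applies.\done

In particular $\ell_c\ell_{c'}\cong\ell_{c'}\ell_c$ for all $c,c'$. So any word
without letters $\kappa$ can be ordered without changing either side of the
formula. It remains to treat ordered words.

\subsection{\normalsize Lines under one cap}
Parity no longer excludes cancellation when letters $\kappa$ are present. We
exclude it by using the cohomology ring of the supergroup.

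\begin{lemma}\label{local}
Let $X$ be a word of $d\geq1$ lines, all of position $i+\hf$.
\begin{enumerate}
\item[(a)] If $X=\ell^d$, then $\tF_iX\cong\bigoplus_{p=0}^{d-1}\tau\ell^{d-1}[-2p]$.
\item[(b)] If $X'$ is obtained from $X$ by deleting a letter $\kappa$, then
$\tF_iX\cong\tau X'\oplus\tau X'[1-2d]$.
\end{enumerate}
\end{lemma}
\pf Twisting by $\Ber$, we may take $i=0$. Then $\ell=\C$, and $\tau$ is the vector
module of $GL_q(1|1)$. All the words in question are induced to $G=GL_q(d|d)$ from
the parabolic subgroup $P$ with Levi factor $M=GL_q(1|1)^d$. Write $g\cdot Y$ for
the sum of shifts $Y[-r]$ with multiplicities the coefficients of a polynomial
$g(t)$. Put $g_d=\prod_{j=1}^d(1-t^{2j})/(1-t^2)$.

By Lemma \ref{pure}, each of $\ell^d$ and $\tau\ell^{d-1}$ is a sum of shifts of a
single irrep, whose $d$ or $d-1$ caps are nested. By Frobenius reciprocity they
receive non-zero maps from $\C$ and $\E$ respectively. Therefore
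\begin{equation}\label{isotypic}
\ell^d\cong g_d\cdot\C,\qquad \tau\ell^{d-1}\cong g_{d-1}\cdot\E .
\end{equation}
Since $\tF_0\C=\E$, part (a) follows. We prove (b) in three stages.

{\em The Ext groups.} By Lemma \ref{formal}(a),
$\Ext^*_P(\C,\C)=\cS:=\C[u_1,\dots,u_d]$. Write $\cS_I=\cS/(u_j:j\in I)$. Let $I$ be
the set of places of the letters $\kappa$ in $X$. Let $I'$ be the set of places of
$\tau$ and the letters $\kappa$ in $\tau X'$. Then
\begin{equation}\label{exts}
\Ext_G^*(\C,X)=\cS_I,\qquad\Ext_G^*(\E,\tau X')=\cS_{I'} .
\end{equation}
This follows from Frobenius reciprocity and Lemma \ref{formal}(a). In the second
formula, only the quotient of $\E$ belonging to the first segment contributes, for
reasons of degree. In the same way $\Ext_G^*(\C,\ell^d)=\cS$ and
$\Ext_G^*(\E,\tau\ell^{d-1})=\cS_{\{1\}}$.

Let $\cA=\Ext_G^*(\C,\C)$ and $\cA'=\Ext_G^*(\E,\E)$. The ring $\cA$ acts on every
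complex by tensoring on the left. By the tensor identity, it acts on our words
through the restriction map $\cA\to\cS$. Note that $u$ acts by zero on $\kappa$ and
on $\tau$, since these have no self-extensions of degree two.

By (\ref{isotypic}), $\cS$ is free over $\cA$ of graded rank $g_d$. So
$\cA\subset\cS$, and $\cA$ has Hilbert series $\prod_{j\le d}(1-t^{2j})^{-1}$.
Likewise $\cS_{\{1\}}$ is free over $\cA'$ of graded rank $g_{d-1}$. So $\cA'$ has
Hilbert series $\prod_{j<d}(1-t^{2j})^{-1}$, and the kernel of $\cA\to\cA'$ is
$\cA\cap(u_1)$.

{\em Identification of $\cA$ and $\cA'$.} First let $d=2$. Then $\tau\ell\cong\E$,
so $\cA'=\C[u_2]$ is a domain. By counting dimensions, $\cA$ contains a non-zero
element $f=u_1(\gamma u_1+\gamma'u_2)$. It acts by zero on $\E$, and hence on
$\ell\tau\cong\E[-2]$. On the other hand, it acts on $\ell\tau$ by $\gamma v^2$,
where $v\in\cA'$ is the action of $u_1$. The cone of $v$ is
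$\kappa\tau\simeq\tau\kappa[-2]$, which is indecomposable because
$\Ext^*(\E,\tau\kappa)=\C$. So $v\neq0$ and $\gamma=0$.

Thus $u_1u_2\in\cA$. The Hilbert series now gives
$\cA=\C[\gamma_1u_1+\gamma_2u_2,\,u_1u_2]$ for some scalars $\gamma_1,\gamma_2$.
Both are non-zero, because $\cS$ is finite over $\cA$.

For general $d$, replace $u_j$ by $(\gamma_2/\gamma_1)^ju_j$. Restriction to $M$
factors through the Levi subgroup with a factor $GL_q(2|2)$ in places $j,j+1$. So
the elements of $\cA$ are symmetric in $u_j$ and $u_{j+1}$, for every $j$. Comparing
Hilbert series, we get
\[
\cA=\C[\sigma_1,\dots,\sigma_d],\qquad\cA'=\cA/(\sigma_d),
\]
where $\sigma_j$ is the $j$-th elementary symmetric polynomial.

{\em Decomposition of the words.} Let $Z_j$ be the cone of
$\sigma_j:\C[-2j]\to\C$, and put $Z_J=\bigotimes_{j\in J}Z_j$. Let $p$ be the number
of letters $\ell$ in $X$. Consider the two cases
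\[
(T,Y,J)=(\C,\,X,\,\{p+1,\dots,d\}),\qquad(\E,\,\tau X',\,\{p+1,\dots,d-1\}).
\]
In both, $Y$ is bounded and all its composition factors are $T$, by
(\ref{isotypic}). The $\sigma_j$ with $j\in J$ form a regular sequence in
$\Ext^*(T,T)$, so $\Ext^*(T,Z_J\otimes T)=\C[\sigma_1,\dots,\sigma_p]$. By
(\ref{exts}), $\Ext^*(T,Y)$ is a polynomial ring in $p$ of the variables $u_k$. It
is therefore free over $\C[\sigma_1,\dots,\sigma_p]$ of graded rank $g_p$.

For $j\in J$, every monomial of $\sigma_j$ contains a variable acting by zero on
$Y$. So $\sigma_j$ acts by zero on $Y$, and the map $Y\to Z_j\otimes Y$ has a
retraction. Composing these retractions, we can extend any map $T[-r]\to Y$ to a map
\[
Z_J\otimes T[-r]\to Z_J\otimes Y\to Y .
\]
Doing this for a homogeneous basis of the free module $\Ext^*(T,Y)$ gives a map
$g_p\cdot(Z_J\otimes T)\to Y$ which is bijective on $\Ext^*(T,-)$. Its cone is
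bounded and has only factors $T$. If the cone were non-zero, its lowest cohomology
would receive a non-zero map from $T$. So the map is an isomorphism, and
\[
\tF_0X\cong g_p\cdot(Z_{p+1}\otimes\dots\otimes Z_d\otimes\E),\qquad
\tau X'\cong g_p\cdot(Z_{p+1}\otimes\dots\otimes Z_{d-1}\otimes\E).
\]
Finally, $\sigma_d$ acts by zero on $\E$, so
$Z_d\otimes\E\cong\E\oplus\E[1-2d]$.\done

\subsection{\normalsize Proof of the product formula}
Let $W$ be ordered, and reduced as in Steps 1 and 2. In each case below we show
that $\bar h_\nu(W)=\phi_C\,\bar h_{\nu'}(W')$ for an ordered word $W'$, or that
$\bar h_\nu(W)$ and $\phi_C$ both vanish. The word $W'$ has one token fewer than $W$.
The lost token is an $\ell$-token if $C$ is even, and an ordinary token otherwise.
Each remaining token stays under, or at an end of, the same caps of $\nu'$. Hence
the other caps keep their kinds and their factors, and the induction is complete.

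{\em Suppose $C$ is unmarked.} Let $d=D_C$. If $d=0$, then $\tF_iW=0$ and
$\phi_C=[0]=0$. Otherwise, since $W$ is ordered, we may move the $x$'s and $y$'s so
that the $d$ lines of position $c$ form a block $X$. The functor $\tF_i$ kills all
the other letters, so it acts on $X$ alone, and Lemma \ref{local} applies. Let $W'$
be $W$ with $X$ replaced by $\tau\ell^{d-1}$ or $\tau X'$. If $C$ is even, then
$\iota(W)-\iota(W')=d-1$, and the factor is
\[
t^{1-d}(1+t^2+\dots+t^{2d-2})=[d].
\]
If $C$ is odd, then $\iota(W)-\iota(W')=d-\hf$, and the factor is
$t^{1/2-d}(1+t^{2d-1})$. These are the required values of $\phi_C$.

{\em Suppose $C$ is marked.} Use (A) to move the lines of position $c$ outwards
across an end $a$ with $w_a$ non-empty. Each move changes $\bar h_\nu$ and $\phi_C$
by the same factor. So we may assume $D_C=0$. If only one of $w_i,w_{i+1}$ is
non-empty, $\tF_i$ replaces it by $x_{i+1}y_i$ or $y_ix_{i+1}$. Then $\iota$ is
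unchanged, and $\phi_C=1$. If both are non-empty, arrange their letters as in the
table. Every Leibniz term not shown has a non-alternating subword $w_a$, and so
vanishes.
\[
\begin{array}{c|c|c|c}
(\eta_i,\eta_{i+1})&\mbox{letters}&\mbox{image under }\tF_i&\iota(W')-\iota(W)\\ \hline
(+,+)&x_iy_i\,x_{i+1}y_{i+1}&0&\\
(-,-)&y_{i+1}x_{i+1}\,y_ix_i&0&\\
(+,-)&x_iy_i\,y_{i+1}x_{i+1}&x_{i+1}y_iy_{i+1}x_{i+1}&-1/2\\
(-,+)&y_ix_i\,x_{i+1}y_{i+1}&y_ix_ix_{i+1}y_i&+1/2
\end{array}
\]
The factors $0$, $0$, $t^{-1/2}$, $t^{1/2}$ agree with $\phi_C$. This proves
Proposition \ref{product}.\done

\subsection{\normalsize Arbitrary irreducible bundles}
We now express each factor of (\ref{bundle}) through pure words. For a diagram
$\xi$, define a pure word $W_\xi$ as follows. It begins with a letter $x_a$ for each
$\times$ and a letter $y_a$ for each $\circ$, in any fixed order. Then, for each cap
$C$, it has a letter $\ell_{e+\hf}$, where $e$ is the left end of the leftmost
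minimal cap which equals $C$ or lies below it. Let $\Xi(\mu)$ be the set of diagrams
with the type and core of $\mu$, all of whose minimal caps are caps of $\mu$. It is
a finite set containing $\mu$.

\begin{lemma}\label{triangular}
Let $\xi\in\Xi(\mu)$. Then $h_\xi(W_\xi)\neq0$. If $h_\nu(W_\xi)\neq0$ and
$\nu\neq\xi$, then $\nu\in\Xi(\mu)$ and $|\nu|<|\xi|$.
\end{lemma}
\pf Each cap of $\xi$ passes over its own letter, so all $D_C\geq1$ when $\nu=\xi$.
Now suppose $h_\nu(W_\xi)\neq0$. Each minimal cap of $\nu$ passes over a token, so
it is a minimal cap of $\xi$. Thus $\nu\in\Xi(\mu)$.

Divide the left ends of $\xi$ into maximal runs of consecutive free vertices. Let
$e$ be the last vertex of a run, and suppose it is the $p$-th left end of $\xi$,
counted from the left. Then $W_\xi$ has $p$ tokens at positions $\leq e+\hf$. They
are matched with distinct caps of $\nu$, so the $p$-th left end of $\nu$ is at most
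$e$. Stepping back along each run, we see that every left end of $\nu$ is at most
the corresponding left end of $\xi$.\done

Hence there are unique rational functions $c_{\xi\mu}(t)$, $\xi\in\Xi(\mu)$, which
solve the finite triangular system
\begin{equation}\label{system}
\sum_{\xi\in\Xi(\mu)}c_{\xi\mu}(t)\,t^{\iota(W_\xi)}\,\Phi_\nu(W_\xi)=\delta_{\nu\mu},
\qquad\nu\in\Xi(\mu).
\end{equation}
By Lemma \ref{pure}, $W_\xi\simeq\bigoplus_\nu h_\nu(W_\xi)\cdot L(\nu)$. In
particular, a shift of $L(\mu_1)\cdots L(\mu_N)$ is a direct summand of
$W_{\mu_1}\cdots W_{\mu_N}$, up to $\simeq$, and so has finite dimensional
cohomology. The product distributes over direct sums, and $h_\nu$ is additive on
them. Applying (\ref{system}) in each factor, we arrive at the Bott--Borel--Weil
theorem in its general form.

\begin{proposition}\label{general}
Let $P$ be any parabolic subgroup of $GL_q(m|n)$, for any parity sequence. Let $V$
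be any irreducible $P$-module, with diagrams $\mu_1,\dots,\mu_N$ as in
(\ref{bundle}). Then $\Rind_P^GV$ has finite dimensional total cohomology, and for
every $\nu$
\[
\sum_r\,[R^r\ind_P^GV:L(\nu)]\,t^r=
\sum_{\xi_j\in\Xi(\mu_j)}c_{\xi_1\mu_1}(t)\cdots c_{\xi_N\mu_N}(t)\,
h_\nu(W_{\xi_1}\cdots W_{\xi_N}),
\]
where each $h_\nu$ on the right is given by Proposition \ref{product}. If the caps
of each $\mu_j$ form a single nested chain, of $k_j\geq 0$ caps, the right side is
the single term
\[
h_\nu(W_{\mu_1}\cdots W_{\mu_N})\Big/\prod_{j}t^{\iota(W_{\mu_j})}[k_j]! .
\]
\end{proposition}

For the last statement, note that $\Xi(\mu)=\{\mu\}$ for a nested chain of $k$ caps,
and that $\Phi_\mu(W_\mu)=[k]!=[1][2]\cdots[k]$. Polynomial irreps have diagrams of
this form \cite{BS}. Twisting by $\Ber$ translates a diagram, and duality reflects
it \cite{HW}. So the single product covers all line bundles, and all bundles whose
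fibre is an outer tensor product of twisted covariant or contravariant tensor irreps.

\section{\normalsize INDUCED MODULES, FLAG SUPERSPACES AND PROJECTIVE SUPERSPACES}
\subsection{\normalsize General consequences}
The multiplicities do not depend on $q$. For the word of a diagram, Proposition
\ref{product} says that $[\nabla(\xi):L(\nu)]$ is $1$ if each cap of $\nu$ has
exactly one end which is a left end in $\xi$, and $0$ otherwise. These are the
classical numbers \cite{Br,BS}. So the irreps have their classical characters, and
Proposition \ref{general} also gives the character of each cohomology group.

\begin{proposition}\label{consequences}
Let $\s$, $P$ and the irreducible $P$-module $V$ be arbitrary.
\begin{enumerate}
\item[(a)] $\Rind_B^G\lambda=0$ if and only if some subword $w_a$ of the word of
$\lambda$ is not alternating.
\item[(b)] The module $\ind_P^GV$ is multiplicity free.
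\item[(c)] If no vertex is a core vertex of two of the diagrams $\mu_j$, then
$\Rind_P^GV$ is a direct sum of shifts of irreducible modules.
\end{enumerate}
\end{proposition}
\pf (a) Suppose all $w_a$ are alternating. Make each vertex with $\eta_a\neq0$ a
left end, using up one of its tokens. For each remaining token in turn, make a left
end of the nearest free vertex on its left which is not yet one. In the resulting
diagram, every marked cap has $\eta_j=0$. Every unmarked cap passes over the token
which created it, so it has $D_C\geq1$. Hence no factor $\phi_C$ vanishes.

(b) If $V$ has highest weight $\lambda$, then $\ind_P^GV\subset\ind_B^G\lambda$. By
Proposition \ref{product}, the lowest coefficient of a non-zero
$h_\nu(\Rind_B^G\lambda)$ is $1$.

(c) The word $W_{\mu_1}\cdots W_{\mu_N}$ is pure, so Lemma \ref{pure} applies to it
and to its direct summands.\done

We also compare with the induced module $\mathcal O^V$ of \cite{Z98}, which is
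defined using only the matrix elements of mixed tensor powers of $\E$ and $\E^*$. By
Lemma \ref{translation}, translation functors take any irrep, including $\C$, to one
without caps. They also connect all irreps without caps, since $\tF_i^2$ and
$\tE_i^2$ interchange an adjacent $\times$ and $\circ$, up to multiplicity. By
adjunction, every indecomposable projective module is therefore a summand of a mixed
tensor power. So the Frobenius reciprocity of \cite{Z98} holds for all finite
dimensional modules, and $\mathcal O^V=\ind_P^GV$. The Borel--Weil theorem of
\cite{Z98} describes a submodule of the socle of $\mathcal O^V$, and the constant
term of Proposition \ref{general} gives all of its composition factors.

\subsection{\normalsize Examples}
Take $GL_q(k+1|k)$ with all simple roots odd. The trivial line bundle on $G/B$ has
the word $x_0(y_0x_0)^k$, with $\iota=k^2/2$. Only the trivial module occurs. Its
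caps are odd, with $D_C=k,k-1,\dots,1$, and so
\[
\sum_r\dim H^r\,t^r=(1+t)(1+t^3)\cdots(1+t^{2k-1}).
\]

For the Levi factor $GL_q(k|k)\times GL_q(l|l)$ and $V=\C$, only the trivial module
occurs, with polynomial $g_{k+l}/g_kg_l$. This is the Poincar\'e polynomial of an
ordinary Grassmannian, in agreement with \cite{SS1} at $q=1$.

Several degrees can occur even when the weight is regular. Take $\s=(+,-,-,+)$ and
the word $x_2y_2y_1x_1$, and name diagrams by their left ends. The diagrams
$\{1,2\}$, $\{0,2\}$ and $\{-1,0\}$ have $h_\nu=t$. The diagram $\{0,1\}$, which is
that of $\Ber$, has $h_\nu=t+t^2$. No others occur. Thus $H^1$ has length four and
$H^2=\Ber$, while the Euler characteristic shows only three factors.

Finally, take the projective superspace of dimension $1|3$. Here $G=GL_q(2|3)$, the
Levi factor is $GL_q(1|0)\times GL_q(1|3)$, and $V=\C$. The relevant word is
$x_0\,y_0y_1\ell_{-1/2}$, and the denominator in Proposition \ref{general} cancels
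$t^{\iota}$. Two diagrams contribute, both with $\circ$ at $1$. The caps
$(0,2),(-1,3)$ give $1$, and the caps $(-1,0),(-2,2)$ give $t$. Hence $H^0=\C$ and
$H^1=\Ber^{-1}\otimes\E^*$. At $q=1$ this agrees with the cohomology of
$\Lambda^\bullet(\mathcal O(-1)^{\oplus3})$ on $\mathbb P^1$, which has dimensions $1$
and $5$.

\end{document}
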